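\documentclass[prb,onecolumn,amsmath,amssymb]{revtex4}
\begin{document}
\title{Two-dimensional charged bosons beyond the Bogoliubov approximation: exact high-density results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sum rule and a variational state are used to determine the ground-state energy of two-dimensional bosons with $1/r$ repulsion, in the thermodynamic limit, one order beyond the Bogoliubov approximation. We prove that the energy per particle is $-Ar_s^{-2/3}+B+o(1)$ Rydberg as $r_s\to0$, with $A=1.29355\ldots$ The constant $B$, previously fitted to Monte Carlo data, is an explicit integral and is strictly positive. Neither a condensate nor the absence of crystalline order is assumed. For all but a vanishing fraction of small $r_s$, we also obtain the first correction to the static structure factor and the two-plasmon continuum of the dynamic one.
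\end{abstract}
\maketitle

\section{Introduction}

Spinless bosons that move in a plane, repel as $1/r$ and are neutralized by a uniform background form one of the simplest quantum plasmas. The ground state depends only on $r_s$, the radius in Bohr units of a disk that contains one particle on average. For small $r_s$ the Bogoliubov approximation predicts an energy per particle $-Ar_s^{-2/3}$.\cite{hines,apaja,abdullaev} Finite couplings have been treated with correlated wave functions\cite{sim,apaja} and by simulation. De Palo, Conti and Moroni\cite{dcm} computed the energy by diffusion Monte Carlo (DMC) for $1\le r_s\le75$. Their equation of state takes its leading term from the approximate theory, assumes that the next term is a constant, and fits that constant. Later simulations moved their freezing point from $r_s\simeq60$ to $66$ and then to $71$.\cite{clark,boninsegni} The energy at high density is not settled either: at $r_s=1$, Refs.~\onlinecite{dcm} and \onlinecite{boninsegni} differ by several error bars.

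In three dimensions the leading term was found by Foldy\cite{foldy} and proved by Lieb and Solovej.\cite{ls,solovej} The constant that follows it was calculated formally.\cite{lee,brueckner,woo} Expansions beyond Bogoliubov theory have been proved for mean-field gases of fixed size.\cite{bps} For the planar Coulomb gas, whose plasmon is gapless, we know of no published proof even of the leading term.

In this work we prove both terms,
\begin{equation}
E(r_s)=-Ar_s^{-2/3}+B+o(1),\qquad A=\frac{3\,\Gamma(2/3)\Gamma(5/6)}{2\sqrt\pi},
\label{main}
\end{equation}
with $B$ given by Eq.~(\ref{B}). The lower bound comes from the third frequency moment of the dynamic structure factor.\cite{puff} That moment was used by Mihara and Puff\cite{mihara} to constrain the structure factor of helium, and Mermin\cite{mermin} bounded the energy of the classical plasma in a related way. Here we identify the remainder of the moment inequality, which makes the bound sharp at the next order without any division into boxes. The upper bound adds a cubic correlation to a Bogoliubov state, as has been done for dilute gases,\cite{yau,basti} in a form that can be evaluated exactly. The same argument gives information on the structure factor and on the excitations.

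\section{Method}

We place $N$ particles in a periodic square and omit the zero Fourier component of the interaction. This is the Ewald Hamiltonian, up to a Madelung energy per particle that vanishes as $N\to\infty$. Let $E_N(r_s)$ be its ground-state energy per particle in Rydberg. With $\kappa=2r_s^{-2/3}$, we measure lengths in units of $a_B/\kappa$ and energies in units of $\kappa^2$ Ry. Then
\begin{equation}
H=-\sum_i\nabla_i^2+\frac1n\sum_{i<j}w(x_i-x_j),\qquad
w(x)=\int_k w_ke^{ik\cdot x},\qquad w_k=\frac1{2|k|},\qquad
n=\frac N{L^2}=\frac1{4\pi r_s^{2/3}}.
\end{equation}
The symbol $\int_k$ means $L^{-2}\sum_{k\ne0}$, or $\int d^2k/(2\pi)^2$ in limiting expressions. The kinetic, potential and total ground-state energies per unit area are $K$, $V$ and $e=K+V$, so that $E_N=64\pi^2ne$. Constants $C$ do not depend on $n$ or $L$.

The quantities of Bogoliubov theory are
\begin{gather}
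\omega_k^2=k^4+2k^2w_k,\qquad s_k=k^2/\omega_k,\qquad X_k=1/s_k-1,\qquad\gamma_k=s_kX_k^2/4,\\
K_0=\int_kk^2\gamma_k,\qquad V_0=\tfrac12\int_kw_k(s_k-1),\qquad e_0=K_0+V_0.
\end{gather}
Evaluating the beta integrals gives $e_0=\frac34V_0=-A/16\pi$. For wave vectors with $k_1+k_2+k_3=0$ we write $s_i=s_{k_i}$, and so on, and set
\begin{equation}
\Omega=\omega_1+\omega_2+\omega_3,\qquad\Lambda=k_1^2+k_2^2+k_3^2,\qquad s_{123}=s_1s_2s_3,\qquad P_i=k_1\cdot k_i .
\end{equation}
We use $\int_2$ for the integral over $k_2$ at fixed $k_1$, and $\iint$ for the integral over both.

For any number $m$ of particles,
\begin{equation}
\sum_{i<j}w(x_i-x_j)\ge-Cm^{3/2}/L .
\label{stab}
\end{equation}
Indeed, let $w_\delta$ have coefficients $w_ke^{-\delta|k|}$. Then $w-w_\delta\ge-C\delta/L^2$, since it is a positive function minus its mean. Positive definiteness gives $\sum_{i<j}w_\delta\ge-Cm/\delta$, and we take $\delta=L/\sqrt m$.

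\subsection{Third-moment inequality}

The ground state $\Psi$ is positive and unique, so it has all the symmetries of the cell. Averages $\langle\cdot\rangle$ and norms $\|\cdot\|$ refer to the weight $\Psi^2$. We put $Y_i=-\nabla_i\ln\Psi$ and $\mathcal L=\Psi^{-1}(H-eL^2)\Psi$, so that $\langle G^*\mathcal LG\rangle=\sum_i\|\nabla_iG\|^2$.

The dynamic structure factor $S(k,\nu)\,d\nu$ is the spectral measure of $\mathcal L$ in the vector $\eta_k=N^{-1/2}\sum_ie^{-ik\cdot x_i}$. Its mass is $S_k$, its first moment is $k^2$, and $V=\frac12\int_kw_k(S_k-1)$. This sum converges absolutely, because the square root of the pair density is in $H^1$ and the pair density is therefore in $H^{1/2}$.

For a smooth potential the third moment is given by Puff's sum rule,\cite{puff}
\begin{equation}
m_3=k^6+12k^2\langle(k\cdot Y_1)^2\rangle+\frac2{nN}\sum_{i\ne j}\big\langle[1-\cos k\cdot(x_i-x_j)]\,(k\cdot\nabla)^2w(x_i-x_j)\big\rangle .
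\end{equation}
Square symmetry and Fourier expansion turn this into $m_3=k^2\omega_k^2+\Delta_k/n-2k^4w_k/N$, where
\begin{equation}
\Delta_k=6k^4K+2\int_q\Phi_k(q)(S_q-1),\qquad
\Phi_k(q)=\tfrac12[d_k(q+k)+d_k(q-k)]-d_k(q),
\label{Delta}
\end{equation}
and $d_k(q)=(k\cdot q)^2w_q$. Define
\begin{equation}
R_k=(\mathcal L-\omega_k)\eta_k,\qquad\mathcal R_k=\langle R_k^*(\mathcal L+2\omega_k)R_k\rangle .
\end{equation}
Since $(\nu-\omega)^2(\nu+2\omega)=\nu^3-3\omega^2\nu+2\omega^3$, we obtain
\begin{equation}
0\le\mathcal R_k\le2\omega_k^3(S_k-s_k)+\Delta_k/n .
\label{star}
\end{equation}
To pass to the Coulomb potential, use $w_\delta$ and let $\delta\to0$ at fixed $N$. The ground state converges in $H^1$. The pair functions that occur are bounded by $C/|x_i-x_j|$ and converge in $L^{3/2}$. The vector $R_k\Psi$ converges in $L^2$, and $\mathcal R_k$ is lower semicontinuous. Thus Eq.~(\ref{star}) survives, and so does the commutator identity (\ref{comm}) below.

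The function $d_k$ is homogeneous of degree one. Its gradient is bounded by $Ck^2$ and its second derivatives by $Ck^2/|q|$. Using the first bound for $|q|\le2|k|$ and the second otherwise gives $|\Phi_k(q)|\le Ck^4w_q$.

Let $V_0^L$ be the lattice sum corresponding to $V_0$, and let $y=\int_kw_k(s_k-S_k)_+$. Then
\begin{equation}
\int_kw_k|S_k-s_k|=2(V-V_0^L)+2y .
\label{L1}
\end{equation}
A constant trial function gives $e\le0$. Hence $V\le0$, $K\le-V\le C+y$ and $|\Delta_k|\le Ck^4(1+y)$. Since $w_kk^4/\omega_k^3$ is integrable, Eq.~(\ref{star}) gives $y\le C(1+y)/n$. For large $n$ and all $L\ge1$ it follows that
\begin{equation}
y\le C/n,\qquad|\Delta_k|\le Ck^4,\qquad V\ge V_0^L-C/n .
\label{apriori}
\end{equation}

\subsection{The remainder of the inequality}

Call a sequence of systems with $n,L\to\infty$ \emph{regular} if $V_0^L-V_0=o(1/n)$, $e\le e_0+o(1)$, and $n(V-V_0)$ is bounded above. All limits in this subsection are taken along such a sequence. Equations (\ref{star})--(\ref{apriori}) give
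\begin{equation}
\int_kw_k|S_k-s_k|\le\frac Cn,\qquad\int_k\frac{w_k\mathcal R_k}{\omega_k^3}\le\frac Cn,\qquad K\le K_0+o(1).
\label{reg}
\end{equation}

Test functions are real and are periodized on the cell. Their Fourier transforms are bounded, rapidly decreasing, and continuous away from the origin. Those with $\hat f\in C_c^\infty(\mathbb R^2\setminus0)$ form the class $\mathcal D$. We write $\omega f$ for the function with transform $\omega_k\hat f$, and define
\begin{equation}
\eta=n^{-1/2}\Big(\sum_i\delta_{x_i}-n\Big),\qquad R(f)=\mathcal L\eta(f)-\eta(\omega f).
\end{equation}
By translation invariance and Eq.~(\ref{reg}),
\begin{equation}
\|\eta(f)\|^2\to\int_ks_k|\hat f|^2,\qquad n\|R(f)\|^2\le C\sup_k\frac{\omega_k^2|\hat f|^2}{w_k}.
\label{norms}
\end{equation}

\medskip\noindent{\bf Lemma 1.} {\it The variables $\eta(f)$ converge jointly in law to centered Gaussians with variance $\int_ks_k|\hat f|^2$. On a fixed square, $\eta$ converges in law in $H^{-3}$, and $g*\eta$ converges in law in every $H^p$ for each test function $g$. The squared norms are uniformly integrable.}

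\medskip\noindent{\it Proof.} We use a Stein-type argument. For $\chi=e^{i\eta(h)}$ with $h\in\mathcal D$,
\[
\mathcal L\chi=\chi\Big[i\eta(\omega h)+iR(h)+\frac1n\sum_i|\nabla h(x_i)|^2\Big].
\]
Define $\mathcal L_0\chi=\chi[i\eta(\omega h)+\int|\nabla h|^2]$. Equation (\ref{norms}) shows that $\|(\mathcal L-\mathcal L_0)\chi\|\to0$. With $h_\tau=e^{-\tau\omega}h$, the function
\[
\chi_\tau=\exp\Big(i\eta(h_\tau)-\int_0^\tau d\tau'\!\int|\nabla h_{\tau'}|^2\Big)
\]
solves $\partial_\tau\chi_\tau=-\mathcal L_0\chi_\tau$. Since $\langle\mathcal L\chi_\tau\rangle=0$ and $h_\tau$ decays exponentially, $\langle\chi_\tau\rangle$ changes by $o(1)$ between $\tau=0$ and $\infty$. Hence $\langle\chi\rangle\to\exp(-\frac12\int_ks_k|\hat h|^2)$. Other test functions follow by approximation.

The local second moments of $\eta$ in $H^{-2}$ and of $g*\eta$ in $H^{p+1}$ are bounded by Eq.~(\ref{reg}). Compactness of the embeddings reduces the remaining claims to finitely many variables $\eta(f)$. For these, convergence in law together with convergence of the second moments implies uniform integrability. $\square$

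\medskip
A subscript $0$ will denote Gaussian averages and norms. The Gaussian $L^2$ space is the Fock space of plasmons, and $\mathcal L_0$ is the free Hamiltonian with dispersion $\omega_k$. The span $\mathcal C$ of the exponentials $\chi$ is dense and invariant under $e^{-\tau\mathcal L_0}$, so it is a core. A two-plasmon state with amplitude $a(k_2,k_3)$ has squared norm $\frac12\iint|a|^2$, and its pairing with $\chi$ is $-\frac12\langle\chi\rangle_0\iint a\sqrt{s_2s_3}\,\hat h_2\hat h_3$. Set
\begin{equation}
Q=\frac{2P_2P_3(1-s_2s_3)}{\sqrt{s_2s_3}}-2\sqrt{s_2s_3}\,(P_2w_2+P_3w_3).
\label{Q}
\end{equation}
At fixed $k_1$ this vertex is bounded and is $O(1/|k_2|)$ at infinity. Let $q(f)$ and $r(f)$ have amplitudes $\hat f_1Q$ and $\hat f_1Q/\Omega$. The first of these will only be paired with elements of $\mathcal C$.

We shall show that $\sqrt nR(f)$ tends weakly to $r(f)$. The Coulomb singularity is controlled by the following estimate, of a kind familiar from mean-field theory.\cite{seiringer}

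\medskip\noindent{\bf Lemma 2.} {\it Let $D$ be a square and $\varphi$ a real symmetric kernel on $D\times D$ with $\int_D\varphi(x,y)\,dy=0$. Put $[\varphi]=\sup_y\|\varphi(\cdot,y)\|_{L^{3/2}}$. For symmetric functions $\Theta,\Theta'$ on $D^m$,
\[
\Big|\Big(\Theta,\sum_{i\ne j}\varphi(x_i,x_j)\Theta'\Big)\Big|\le C_D\,m\,[\varphi]\,\|\Theta\|_{H^1}\|\Theta'\|_{H^1}.
\]}

\noindent{\it Proof.} Norms here refer to Lebesgue measure. Let $p_i$ be the average over $x_i$. The H\"older and Sobolev--Poincar\'e inequalities give
\[
\big\||\varphi_{ij}|^{1/2}(1-p_ip_j)\Theta\big\|^2\le C[\varphi]\big(\|\nabla_i\Theta\|^2+\|\nabla_j\Theta\|^2\big).
\]
This bounds the terms with $1-p_ip_j$ on both sides. Since $p_ip_j\varphi_{ij}p_ip_j=0$, there remain $\sum(\Theta,\varphi_{ij}p_ip_j\Theta')$ and its mirror image.

Solve the Neumann problem in $x$ to write $\varphi=\nabla_x\cdot g$. Then $\|g\|_{L^2}\le C[\varphi]$, and $g$ has zero average in $y$. For fixed $i$, the sum over $j$ is at most $\|\nabla_i\Theta\|\,\|\sum_jg(x_i,x_j)p_jp_i\Theta'\|$. The operator $\sum_jg(x_i,x_j)p_j$ moves one particle from the constant orbital to an orthogonal one. The square of the last norm is therefore at most
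\[
Cm\|g\|^2\Big(\Theta',\Big[1+\sum_j(1-p_j)\Big]\Theta'\Big)\le Cm[\varphi]^2\|\Theta'\|_{H^1}^2 .
\]
Finally, $\sum_i\|\nabla_i\Theta\|\le\sqrt m\,\|\Theta\|_{H^1}$. $\square$

\medskip\noindent{\bf Lemma 3.} {\it For $f\in\mathcal D$ and $\chi\in\mathcal C$,
\[
\sqrt n\langle\chi R(f)\rangle\to\langle\chi\,r(f)\rangle_0,\qquad
\sqrt n\langle(\mathcal L\chi)R(f)\rangle\to\langle(\mathcal L_0\chi)\,r(f)\rangle_0 .
\]}

\noindent{\it Proof.} It suffices to show, for $\chi=e^{i\eta(h)}$, that
\begin{equation}
\sqrt n\,\big\langle(\mathcal L_0\chi)R(f)+\chi R(\omega f)\big\rangle\to\langle\chi\,q(f)\rangle_0 .
\label{key}
\end{equation}
Indeed, for $\chi_\tau$ and $f_\tau=e^{-\tau\omega}f$ the left side equals $-\partial_\tau\sqrt n\langle\chi_\tau R(f_\tau)\rangle$. Integration over $\tau$, justified by Eq.~(\ref{norms}), produces the denominator $\Omega$ and gives the first limit. Equation (\ref{key}) then gives the second. By Eq.~(\ref{norms}) and density in Schwartz space, we may prove Eq.~(\ref{key}) for $f\in C_c^\infty(\mathbb R^2)$ instead.

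\emph{Step 1: the commutator.} Let $D$ be a square containing a unit neighborhood of the support of $f$. Choose $\psi_0\in C_c^\infty$, nonnegative and equal to one on $D$. Choose $\vartheta\in C_c^\infty(\mathbb R)$ with $0\le\vartheta\le1$ and $\vartheta=1$ near zero. Put $\theta=\vartheta(\eta(\psi_0)/\sqrt n)$ and $\Xi=\theta\chi$.

On the support of $\theta$ there are at most $Cn$ particles in $D$, and $\nabla_i\theta=0$ for $x_i\in D$. Moreover $\theta\to1$ in probability, and each derivative of $\vartheta$ brings a factor $n^{-1/2}$. Lemma 1 therefore gives $\|\Xi-\chi\|\to0$ and $\|\mathcal L\Xi-\mathcal L_0\chi\|\to0$.

We use $[\nabla^2,[\nabla^2,f]]=\nabla^4f+4\nabla\cdot f''\nabla$, where $f''$ is the Hessian. Evaluating $[H,[H,\eta(f)]]$ between $\Xi\Psi$ and $\Psi$ gives
\begin{equation}
\sqrt n\,\big\langle(\mathcal L\Xi)R(f)+\Xi R(\omega f)\big\rangle
=-4\sum_i\big\langle(\Xi Y_i-\nabla_i\Xi)\cdot f''(x_i)Y_i\big\rangle+\langle\Xi\,\Pi(\varphi)\rangle .
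\label{comm}
\end{equation}
Here $\varphi(x,y)=[\nabla f(x)-\nabla f(y)]\cdot\nabla w(x-y)$ and
\[
\Pi(\varphi)=\frac1n\sum_{i\ne j}\varphi(x_i,x_j)-2\sum_i\int\varphi(x_i,y)\,dy .
\]
The terms linear in the density have cancelled because $\int\varphi\,dy=-w*\nabla^2f$ and $\omega_k^2=k^4+2k^2w_k$.

\emph{Step 2: the kinetic term.} Take a radial $u\in\mathcal D$ and set $Z=\nabla u*\eta$. Let $\psi\in C_c^\infty(D)$ be nonnegative and equal to one on the support of $f$. Integration by parts, $2\langle g\cdot Y_i\rangle=\langle\nabla_i\cdot g\rangle$, gives
\[
\sum_i\Big\langle\theta\psi(x_i)\Big|Y_i-\frac{Z(x_i)}{\sqrt n}\Big|^2\Big\rangle
\le K\!\int\!\psi-\big\langle\theta\,\eta(\nabla\cdot(\psi Z))\big\rangle
+\frac1n\sum_i\big\langle\theta\psi(x_i)\big[\nabla^2u(0)+|Z(x_i)|^2\big]\big\rangle .
\]
By Lemma 1, Eq.~(\ref{reg}) and the bound on the particle number, the upper limit of the right side is at most
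\[
\Big(\int\psi\Big)\int_kk^2\big[\gamma_k-\hat u(1-s_k)+\hat u^2s_k\big]
=\Big(\int\psi\Big)\int_kk^2s_k(\hat u-X_k/2)^2 .
\]
This can be made arbitrarily small. By the Schwarz inequality we may thus replace $Y_i$ by $Z(x_i)/\sqrt n$ in Eq.~(\ref{comm}), take the limit, and then let $\hat u\to X/2$. The limit is $-4\int\langle\chi(Z-i\nabla h)\cdot f''Z\rangle_0\,dx$. The covariance of $Z$ with $\eta(h)$ tends to $\nabla(1-s)h/2$, and the contraction of $Z$ with itself drops out since $\int f''=0$. After symmetrization in $k_2,k_3$, the kinetic term tends to
\begin{equation}
-\langle\chi\rangle_0\iint\hat f_1\hat h_2\hat h_3\,P_2P_3(1-s_2s_3).
\label{kin}
\end{equation}

\emph{Step 3: the potential term.} Split $w=w^<+w^>$ with $w^<(x)=\zeta(x/\delta)/4\pi|x|$, where $\zeta$ is a smooth radial cutoff to the unit disk, equal to one near zero. Split $\varphi$ accordingly. The marginal of $\varphi^<$ is $\mu=-w^<*\nabla^2f$, which is $O(\delta)$ with all its derivatives and has integral zero. Fix $\mu_0\in C_c^\infty(D)$ with integral one, and write
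\[
\varphi=\varphi^>+(\mu\otimes\mu_0+\mu_0\otimes\mu)+\varphi' .
\]
Then $\varphi'$ is supported in $D\times D$, has zero marginals, and satisfies $[\varphi']\le C\delta^{1/3}$.

Apply Lemma 2 to $\Xi\Psi$ and $\Psi$, with the particles outside $D$ held fixed, and integrate over those particles. We have $m\le Cn$, and both functions have bounded kinetic energy in $D$. Hence $|\langle\Xi\Pi(\varphi')\rangle|\le C\delta^{1/3}$.

For the smooth kernels, $\Pi(\varphi)=\iint\varphi\,d\eta\,d\eta-n^{-1}\sum_i\varphi(x_i,x_i)$. The middle kernel therefore contributes $O(\delta)$. The first gives $\Pi(\varphi^>)=2\int\nabla f\cdot(\nabla w^>*\eta)\,d\eta$, to which Lemma 1 applies. Its Gaussian mean vanishes by translation invariance. Letting $\delta\to0$ last, we find that the potential term tends to
\begin{equation}
\langle\chi\rangle_0\iint\hat f_1\hat h_2\hat h_3\,s_2s_3(P_2w_2+P_3w_3).
\label{pot}
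\end{equation}
The sum of Eqs.~(\ref{kin}) and (\ref{pot}) is $\langle\chi\,q(f)\rangle_0$. $\square$

\medskip
Now expand the inequalities $\|\sqrt nR(f)-\chi\|^2\ge0$ and $\|\mathcal L^{1/2}(\sqrt nR(f)-\chi)\|^2\ge0$, use Lemma 3, and optimize over the core $\mathcal C$. This gives
\begin{equation}
\liminf n\|R(f)\|^2\ge\|r(f)\|_0^2,\qquad
\liminf n\|\mathcal L^{1/2}R(f)\|^2\ge\|\mathcal L_0^{1/2}r(f)\|_0^2 .
\label{lsc}
\end{equation}
Applying the first inequality to $\sqrt\omega f$ and adding twice the result to the second, we get
\begin{equation}
\liminf n\int_k|\hat f|^2\mathcal R_k\ge\int_k|\hat f|^2\mathcal R_k^0,\qquad
\mathcal R^0_{k_1}=\frac12\int_2Q^2\,\frac{\Omega+\omega_1}{\Omega^2}.
\label{R0}
\end{equation}
Equations (\ref{Delta}) and (\ref{reg}) also give $\Delta_k\le\Delta^0_k+o(1)$, locally uniformly, where
\begin{equation}
\Delta^0_{k_1}=\int_2\big[12k_1^2P_2^2\gamma_2+2(s_2-1)(P_3^2w_3-P_2^2w_2)\big].
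\label{D0}
\end{equation}
Multiply Eq.~(\ref{star}) by $nw_k/4\omega_k^3$ and sum over $k$. Use Eq.~(\ref{R0}) with $|\hat f|^2$ increasing to $w_k/4\omega_k^3$, and use the bound $|\Delta_k|\le Ck^4$ for domination. Along every regular sequence we obtain
\begin{equation}
\liminf n(V-V_0)\ge\frac12\int_kw_kS_k^{(1)},\qquad S^{(1)}_k=\frac{\mathcal R_k^0-\Delta_k^0}{2\omega_k^3}.
\label{Vlow}
\end{equation}

\subsection{Variational state}

For the upper bound we work in Fock space, keeping the coupling $1/n$ fixed. Here sums include $k=0$, with $w_0=0$. Let $s'_k=\max(s_k,1/n)$, and let $\gamma'_k$ be the corresponding value of $\gamma_k$. Write the boson field as $\sqrt{n_0}+c(x)$, where
\[
c=\frac\xi2+i\phi,\qquad\xi_k=\sqrt{s_k'}\,(b_k+b_{-k}^\dagger),\qquad\phi_k=\frac{b_k-b^\dagger_{-k}}{2i\sqrt{s'_k}} .
\]
Let $t$ be a real, continuous, symmetric function of $|k_1|,|k_2|,|k_3|$, with compact support and equal to one near the origin. Let $\sigma(x)$ be the $b$-normal-ordered square $:\!\phi(x)^2\!:$ with the factor $t$ inserted in its Fourier representation.

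The operator $\frac13\int\!:\!\sigma\phi\!:dx$ is a real polynomial in finitely many commuting amplitudes. It generates a unitary transformation that leaves $\phi$ unchanged and replaces $\xi$ by $\xi-\sigma/\sqrt{n_0}$, exactly. Our trial state is this unitary applied to the $b$ vacuum. Expectations are then vacuum expectations, with the density operator replaced by
\begin{equation}
n_0+\sqrt{n_0}\,\xi+(c^\dagger c-\sigma)-\frac{:\!\xi\sigma\!:}{2\sqrt{n_0}}+\frac{\sigma^2}{4n_0}.
\label{dens}
\end{equation}
The mean density is $\bar n=n_0+\int_k\gamma'_k+\langle\sigma^2\rangle/4n_0$. We choose $n_0$ so that $\bar n=n-1/n$, which gives $n_0=n-\int_k\gamma_k+o(1)$.

Let $L\to\infty$ at fixed $n$. The kinetic energy per unit area is
\[
\int_kk^2\gamma'_k+\frac1{n_0}\iint\frac{k_1^2t^2}{32s_2's_3'} .
\]
The potential energy is $(2n)^{-1}\int_kw_k(\Sigma_k-\bar n)$, where $\Sigma_k$ is the spectral density of the operator (\ref{dens}). Components with different numbers of quanta are orthogonal, and they contribute to $\Sigma_k$ as follows.

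(i) The one-quantum part gives $n_0s'_k$.

(ii) The operator $c^\dagger c-\sigma$ has two-quantum amplitude $-(1-s_2's_3'-t)/2\sqrt{s_2's_3'}$. It gives $\int_2(1-s_2's_3'-t)^2/8s_2's_3'$.

(iii) The three-quantum part gives $(4n_0)^{-1}$ times the convolution of $s'$ with the spectral density of $\sigma$, plus an exchange term of compact support. Subtracting the last term of $\bar n$ turns $s'$ into $s'-1$. The contribution to the energy is then $O(n^{-2})$.

(iv) The operator $\sigma^2/4n_0$ has two- and four-quantum amplitudes of compact support, bounded by $Cn^{-1}\prod_i(s_i')^{-1/2}$. They change the energy by $O(n^{-2}\ln n)$, because on bounded sets $\iint w_{p+k_2+k_3}/s_2's_3'\le C\ln n$ uniformly in $p$.

Using $s'$ instead of $s$ raises the Bogoliubov energy by $O(n^{-5/3})$. The trial energy per unit area is therefore at most
\begin{equation}
e_0+\frac1n\iint U+o(1/n),\qquad
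U=\frac{k_1^2t^2}{32s_2s_3}+\frac{w_1(1-s_2s_3-t)^2}{16s_2s_3}-\frac{s_1w_1(\gamma_2+\gamma_3)}4 .
\label{U}
\end{equation}
Dominated convergence allowed us to replace $s'$ by $s$ in $U$. Near the origin this relies on $t=1$; with $t=0$ the integral would diverge logarithmically. Where $t=0$ we have
\[
U=w_1\big[X_2X_3(1+s_2s_3)/16+(1-s_1)(\gamma_2+\gamma_3)/4\big],
\]
which is integrable away from the origin.

It remains to fix the particle number. The ground-state energy of $m$ particles in the cell does not increase with $m$: a particle added in the constant orbital costs nothing, and the bosonic ground state is the absolute one. Sectors with $m\le N$ thus have energy at least $eL^2$, which is nonpositive. The trial state has mean particle number $N-L^2/n$ and variance $O(L^2)$ at fixed $n$. By Eq.~(\ref{stab}) and Chebyshev's inequality, the sectors with $m>N$ contribute at least $-o(L^2)$. Hence Eq.~(\ref{U}) bounds $\limsup_{L\to\infty}e$ from above.

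\section{Results}

\subsection{Ground-state energy}

Define
\begin{equation}
M=\sum_{i<j}k_i\cdot k_j\,X_iX_j,\qquad
I=\frac{s_{123}}{24}\Big[\Lambda X_1X_2X_3-\frac{M^2}\Omega\Big],\qquad
e_1=\iint I,\qquad B=64\pi^2e_1 .
\label{B}
\end{equation}
The two terms have the form of the pair and triplet contributions of correlated-basis theory.\cite{lee,chang} The first is integrable because $k^2(1-s_k)$ is bounded and $1-s_k$ is integrable. The second is integrable because $s_{123}(k_1\cdot k_2X_1X_2)^2\le16k_1^2\gamma_1k_2^2\gamma_2$ and $\Omega\ge\sqrt{\omega_1\omega_2}$. Let $B_J$ be the contribution of the first term to $B$.

\medskip\noindent{\bf Theorem 1.} {\it The ground-state energy per particle satisfies
\[
\lim_{r_s\to0}\ \limsup_{N\to\infty}\big|E_N(r_s)+Ar_s^{-2/3}-B\big|=0 ,
\]
and $0<B_J/4\le B<B_J$.}

\medskip\noindent{\it Upper bound.} Put $\alpha=1-s_2s_3$ and $\beta=s_2+s_3-2s_2s_3$. The function $t_0=\alpha-s_1\beta$ is symmetric in the three indices. We have
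\[
2w_1=k_1^2(s_1^{-2}-1),\qquad\alpha-\beta=(1-s_2)(1-s_3),\qquad\frac{\alpha\beta}{s_2s_3}=4(\gamma_2+\gamma_3)+2(\alpha-\beta).
\]
Expanding $U$ about $t_0$ with these relations gives
\[
U=\frac{k_1^2}8\prod_i(1-s_i)+\frac{k_1^2}2(\gamma_2\gamma_3-\gamma_1\gamma_2-\gamma_1\gamma_3)
+\frac{k_1^2}{16}(X_2X_3-X_1X_2-X_1X_3)(t-t_0)+\frac{\omega_1(t-t_0)^2}{32s_{123}} .
\]
Average over permutations, using $k_1^2-k_2^2-k_3^2=2k_2\cdot k_3$. The second term becomes $\frac13\sum_{i<j}k_i\cdot k_j\gamma_i\gamma_j$, whose integral vanishes. The third becomes $M(t-t_0)/24$. Completing the square,
\begin{equation}
\iint U=e_1+\iint\frac{\Omega\,(t-t_*)^2}{96s_{123}},\qquad t_*=t_0-\frac{2s_{123}M}\Omega .
\end{equation}
Near the origin $t_0-1=O(\Lambda^{3/2})$, and everywhere $|t_0|\le\sum_{i<j}(1-s_i)(1-s_j)$. The last integral is therefore finite for every admissible $t$. It can be made arbitrarily small, since continuous functions with compact support away from the origin are dense in the weighted $L^2$ space. Thus
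\begin{equation}
\limsup_{L\to\infty}e\le e_0+e_1/n+o(1/n).
\label{upper}
\end{equation}

\noindent{\it Lower bound.} We first show that the right side of Eq.~(\ref{Vlow}) equals $2e_1$. Let $G=P_2X_2+P_3X_3$, so that $M=X_1G+k_2\cdot k_3X_2X_3$. Insert $2w_i=k_i^2X_i(2+X_i)$ and $\omega_i=k_i^2(1+X_i)$ in Eq.~(\ref{Q}). Comparing the coefficients of $X_2$, $X_2^2$ and $X_2X_3$ gives
\[
Q=\sqrt{s_2s_3}\,(k_1^2M-\Omega G).
\]
Let $\partial$ denote the derivative with respect to $w_1$ at fixed wave vectors. Then $\partial\omega_1=s_1$, $\partial s_1=-s_1^2/\omega_1$ and $\partial M=G/\omega_1$. With $\bar s_i=1-s_i$,
\[
6\,\partial I=\frac{s_1^2\Lambda\bar s_2\bar s_3}{4\omega_1}
+\frac{s_{123}}4\Big[\frac{s_1M^2}{\Omega^2}+\frac{s_1M^2}{\omega_1\Omega}-\frac{2MG}{\omega_1\Omega}\Big].
\]
The terms with $\Omega$ in the denominator cancel in the following difference:
\begin{align}
Q^2\frac{\Omega+\omega_1}{\Omega^2}-24\omega_1^3\,\partial I
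&=s_2s_3\big[G^2(\omega_2+\omega_3+2k_1^2)-2k_1^2\,k_2\cdot k_3\,X_2X_3G\big]-k_1^4\Lambda\bar s_2\bar s_3\nonumber\\
&=T+(2\leftrightarrow3),
\label{diff}
\end{align}
where
\[
T=P_2^2\bar s_2^2\Big(\frac{s_3k_2^2}{s_2^2}+\frac{k_3^2+2k_1^2s_3}{s_2}\Big)
+\bar s_2\bar s_3\Big[2P_2P_3\Big(\frac{k_2^2}{s_2}+k_1^2\Big)-2k_1^2\,k_2\cdot k_3\,P_2X_2-\frac{k_1^4\Lambda}2\Big].
\]
Substitute $P_3=-k_1^2-P_2$, $k_3^2=k_1^2+2P_2+k_2^2$ and $k_2\cdot k_3=-P_2-k_2^2$. Collecting the terms of order zero and one in $\bar s_3$ gives
\[
T=(12k_1^2P_2^2+8P_2^3)\gamma_2+2(s_3-s_2)w_2P_2^2-\tfrac12k_1^2\Lambda\bar s_2\bar s_3(P_2-P_3).
\]
The last term cancels in the symmetrized sum, and $P_2^3\gamma_2$ integrates to zero. What remains of Eq.~(\ref{diff}) is the integrand of Eq.~(\ref{D0}) plus its image under $2\leftrightarrow3$. Its integral over $k_2$ is $2\Delta^0_{k_1}$, and so
\begin{equation}
S^{(1)}_{k_1}=6\int_2\partial I .
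\label{S1}
\end{equation}
Since $|w_1\partial X_1|\le X_1$, $|w_1\partial s_1|\le s_1$ and $w_1\partial\Omega\le\Omega$, the bounds given after Eq.~(\ref{B}) also dominate $w_1\partial I$. Under $w\to\lambda w$, the substitution $k\to\lambda^{1/3}k$ shows that $e_1\to\lambda^2e_1$. Differentiating at $\lambda=1$,
\[
\frac12\int_kw_kS^{(1)}_k=3\iint w_1\,\partial I=2e_1 .
\]

It follows that
\begin{equation}
\liminf_{n\to\infty}\ \liminf_{L\to\infty}\ n(V-V_0)\ge2e_1 .
\label{V2}
\end{equation}
Otherwise, by Eq.~(\ref{upper}), taking $L$ large enough at each $n$ would give a regular sequence that violates Eq.~(\ref{Vlow}). In Rydberg, the potential energy per particle $V_N=64\pi^2nV$ therefore obeys $\liminf_NV_N\ge-\frac43Ar_s^{-2/3}+2B-o(1)$.

When lengths are measured in units of the interparticle distance, $r_s$ is a coupling constant. The Hellmann--Feynman theorem then gives
\begin{equation}
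r_s^2E_N(r_s)=\int_0^{r_s}r\,V_N(r)\,dr .
\label{HF}
\end{equation}
Equation (\ref{stab}) shows that $rV_N(r)\ge-C$. Fatou's lemma yields $\liminf_NE_N\ge-Ar_s^{-2/3}+B-o(1)$, which matches Eq.~(\ref{upper}).

\medskip\noindent{\it Sign of $B$.} We show that $M^2\le\frac34\Lambda\Omega X_1X_2X_3$. Order the wave vectors so that $|k_1|\le|k_2|\le|k_3|$, which implies $k_2\cdot k_3\le0$. Put $\rho=|k_3|/|k_2|\le1+|k_1|/|k_2|$ and $\bar X=\sqrt{X_2X_3}$. Since $X_k$ decreases and $|k|^3X_k$ increases with $|k|$, we have $1\le X_2/X_3\le\rho^3$. Also $k^2X_k<\omega_k$ and $G=-k_1^2X_3+P_2(X_2-X_3)$.

If $M>0$, then $G>0$, so $P_2>0$ and $\Lambda\ge4k_1^2$. From $\rho^{3/2}-\rho^{-3/2}\le3(\rho-1)$ on $[1,2]$ we get $G\le3k_1^2\bar X$. Hence $M^2/X_1X_2X_3\le9k_1^2\omega_1\le\frac34\Lambda\Omega$.

If $M\le0$, we use $-G\le\sqrt2\,k_1^2\bar X$. This is immediate for $P_2\ge0$. For $P_2<0$ it follows from $P_2\ge-k_1^2/2$ and $\rho^2\le2$. Hence
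\[
\frac{M^2}{X_1X_2X_3}\le\big(|k_1|\sqrt{2\omega_1}+|k_2|\sqrt{\omega_3}\big)^2\le(k_1^2+k_2^2)(2\omega_1+\omega_3)\le\tfrac23\Lambda\Omega .
\]
This completes the proof of Theorem 1. $\square$

\medskip
In real space the pair term reduces to
\begin{equation}
B_J=4\int_0^\infty\mathcal H(r)\mathcal H'(r)^2\,r\,dr,\qquad\mathcal H(r)=\int_0^\infty(1-s_k)J_0(kr)\,k\,dk .
\end{equation}
A trapezoidal evaluation by hand gives $B_J\approx0.161$. This figure has no certified error and is not used in the proofs.

Table \ref{tab} shows the published energies with the leading term removed. The variational (VMC) energies use a pair-product wave function and exceed the DMC ones by only $0.002$ Ry, which suggests that the triplet term is small and that $B\approx0.16$. The interpolation formula of Ref.~\onlinecite{dcm} has the constant term $0.159$. Theorem 1 justifies the constant assumed there and replaces the fitted value by an exact expression. It has no error estimate at $r_s=1$, so it does not decide between the two simulations at that density.

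\begin{table}[h]
\caption{Published energies per particle plus $Ar_s^{-2/3}$, in Rydberg. The limit of the exact quantity as $r_s\to0$ is $B$.}
\label{tab}
\begin{tabular}{rlll}\hline\hline
$r_s$ & VMC\cite{dcm} & DMC\cite{dcm} & Path integral\cite{boninsegni}\\\hline
5 & 0.1249 & 0.12336(5) & 0.1230(2)\\
2 & 0.1430 & 0.1409(2) & 0.137(2)\\
1 & 0.1509 & 0.1488(5) & 0.134(2)\\\hline\hline
\end{tabular}
\end{table}

\subsection{Static structure factor and excitation spectrum}

Equations (\ref{star}) and (\ref{apriori}) give $S_k\ge s_k-Ck^4/n\omega_k^3$ for every $k$ and every small $r_s$, uniformly in $L\ge1$. The agreement of the two energy bounds gives more.

\medskip\noindent{\bf Theorem 2.} {\it Let $\psi(k)$ be continuous with compact support away from the origin, and let $\tau\ge0$. Then
\begin{align}
n\int_k\psi(k)\,(S_k-s_k)&\to\int_k\psi(k)\,S^{(1)}_k,\label{static}\\
n\int_k\psi(k)\int e^{-\tau\nu}(\nu-\omega_k)^2S(k,\nu)\,d\nu&\to\frac12\iint\psi(k_1)\,e^{-\tau(\omega_2+\omega_3)}\frac{Q^2}{\Omega^2},\label{dynamic}
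\end{align}
in the following sense. For every $\epsilon>0$, the fraction of the interval $(0,r_s)$ on which the two sides differ by more than $\epsilon$ tends to zero when $\limsup_{N\to\infty}$ is taken first and then $r_s\to0$.}

\medskip\noindent{\it Proof.} Let $W_N(r)=V_N(r)+\frac43Ar^{-2/3}-2B$. By Theorem 1 and Eq.~(\ref{HF}), $r_s^{-2}\int_0^{r_s}rW_N\,dr$ tends to zero in the iterated limit. By Eq.~(\ref{V2}), the same holds for the negative part of $W_N$, and hence for $|W_N|$. So $W_N$ is small outside a vanishing fraction of the interval. It therefore suffices to prove the two limits along regular sequences with $n(V-V_0)\to2e_1$.

Along such a sequence every inequality leading to Eq.~(\ref{Vlow}) is saturated. Thus $K\to K_0$ and $\Delta_k\to\Delta_k^0$. The slack in Eq.~(\ref{star}), integrated against $nw_k/\omega_k^3$, tends to zero. Equations (\ref{lsc}) and (\ref{R0}) become limits with equality. This proves Eq.~(\ref{static}) for $\psi=|\hat f|^2$.

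Lemma 3 and the convergence of the norms give $\|\sqrt nR(f)-\chi\|\to\|r(f)-\chi\|_0$ for $\chi\in\mathcal C$. Duhamel's formula gives $\|e^{-\tau\mathcal L}\chi-e^{-\tau\mathcal L_0}\chi\|\to0$. Letting $\chi$ approach $r(f)$, we obtain
\[
n\langle R(f)e^{-\tau\mathcal L}R(f)\rangle\to\langle r(f)e^{-\tau\mathcal L_0}r(f)\rangle_0 ,
\]
which is Eq.~(\ref{dynamic}) for $\psi=|\hat f|^2$. Both sides of each relation depend only on the even part of $\psi$, so the general case follows by uniform approximation and Eq.~(\ref{reg}). $\square$

\medskip
Convergence of Laplace transforms implies weak convergence of the underlying measures. In this weak sense, and for the densities covered by Theorem 2, the spectrum away from the plasmon line is
\begin{equation}
S(k_1,\nu)\simeq2\pi r_s^{2/3}\int_2\frac{Q^2}{(\nu^2-\omega_1^2)^2}\,\delta(\nu-\omega_2-\omega_3).
\end{equation}
In Ref.~\onlinecite{dcm} the weight outside the main mode was modeled by a single delta function. At high density it is this two-plasmon continuum, with no adjustable parameter.

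In conclusion, we have proved the first two terms of the high-density equation of state of two-dimensional charged bosons, and obtained the corresponding corrections to the density correlations for most densities. The argument gives no rate for the remainder in Eq.~(\ref{main}) and does not locate the freezing transition. It supplies an exact limit against which simulations and approximate theories can be tested.

\end{document}
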